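# A counterexample to the Greenfield–Wallach and Katok conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 7$ we construct a smooth real vector field on the compact Lie group $\mathbb T^d\times \mathrm{SU}(2)$ that is globally hypoelliptic and cohomology-free. This disproves the Greenfield–Wallach conjecture, and Katok's conjecture for flows, in every dimension at least $10$. A return map disproves the conjecture for diffeomorphisms in every dimension at least $9$.

## 1. Introduction

Let $X$ be a smooth real vector field on a closed connected manifold $M$. It is *globally hypoelliptic* if every distribution $u$ with $Xu\in C^\infty(M)$ is smooth. It is *cohomology-free* if every $\varphi\in C^\infty(M)$ can be written as $Xu+c$, with $u$ smooth and $c$ constant.

Constant Diophantine fields on tori have both properties. Greenfield and Wallach [GW] conjectured in 1973 that, up to smooth conjugacy, there are no other globally hypoelliptic fields. Katok [Hu, Ka] made the same conjecture for cohomology-free fields, and the version for diffeomorphisms goes back to Herman [He]. The two conjectures for vector fields are equivalent [CC, Fo].

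Global hypoellipticity and global solvability are the applications for which Ruzhansky and Turunen [RT] introduced their quantization on compact Lie groups and on $S^3$; see also [RTW]. The conjecture predicts that no non-abelian compact Lie group carries a globally hypoelliptic real vector field; see [KMR, §4].

The best previous results are the following.

- The conjecture holds in dimension $2$ [GW] and in dimension $3$ (Forni [Fo], Kocsard [Ko], Matsumoto [Ma], building on F. and J. Rodriguez Hertz [RH]).
- It holds for homogeneous flows and for partially hyperbolic flows (Flaminio, Forni and Rodriguez Hertz [FFR]).
- It holds for all vector fields on nilmanifolds (Sandfeldt [Sa]).
- It holds for almost reducible quasi-periodic cocycles with fibres of compact type (Karaliolios [Kar]).
- In the other direction, Avila, Fayad and Kocsard [AFK] constructed diffeomorphisms of manifolds other than tori whose coboundaries are *dense* among smooth functions of mean zero.

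We show that the conjecture is false. Let $\mathbb T=\mathbb R/\mathbb Z$. Identify $\mathrm{SU}(2)$ with the unit quaternions $S^3$, and let $\mathfrak g$ be the imaginary quaternions.

**Theorem 1.** *Let $d\ge7$. For Lebesgue almost every $\alpha\in\mathbb R^d$ there are $a^+,a^-\in C^\infty(\mathbb T^d,\mathfrak g)$ such that the vector field $X$ on $M=\mathbb T^d\times S^3$ given by*
$$\dot\theta=\alpha,\qquad \dot g=a^+(\theta)\,g-g\,a^-(\theta)\tag{1}$$
*has the following properties.*

1. *For every $\varphi\in C^\infty(M)$ of Haar mean zero, the equation $Xu=\varphi$ has a smooth solution.*
2. *$X$ is globally hypoelliptic.*

**Corollary 2.** *For every $n\ge6$ there is a smooth volume-preserving diffeomorphism $f$ of $\mathbb T^n\times S^3$ such that every smooth function of mean zero equals $u\circ f-u$ for some smooth $u$.*

These manifolds are not tori, since $\pi_3\neq0$. We make no claim about flows in dimensions $4$ to $9$, or about real-analytic fields.

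In the notation of [RT], the full symbol of $X$ at the representation $(k,l)$ is
$$2\pi i(k\cdot\alpha)I+dt^l\big(g^{-1}a^+(\theta)g-a^-(\theta)\big).$$
It is singular at every point when $k=0$ and $l$ is an integer, so the hypoellipticity does not come from inverting the symbol.

**Outline.** We renormalize the linear flow on $\mathbb T^d$ along a sequence of scales. At scale $j$, each cocycle $a^\pm$ is conjugate, up to a superpolynomially small error, to a generator $Z_j^\pm$ of large amplitude and low frequency, which we call a *program*. Non-commutativity converts amplitude into frequency. As a result, one run of $Z_j^\pm$ can reproduce the effect of the much finer program $Z_{j+1}^\pm$, conjugated by a Haar-distributed map. This makes the limit smooth even though consecutive scales are only polynomially separated.

While a program is idle, its conjugacy to the next scale is Haar distributed. The left and right programs never run at the same time, so at every moment one of them averages over the fibre. This yields superpolynomial decay of smoothed ergodic averages, which solves the equation.

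Successive conjugation comes from Anosov and Katok [AK], and equidistributed conjugacies are used in [AFK]. Prescribed maps are realized as renormalizations in [BGH]. The device of letting each level simulate the next is borrowed from self-simulating tilings [DRS]. No results of these four papers are used.

## 2. Conventions

Put
$$n=d-1\ge6,\qquad \eta=\frac1{100n},\qquad \Lambda_j=2^{(3/2)^j}.$$
We write $\Lambda$ for $\Lambda_j$, so that $\Lambda_{j+1}=\Lambda^{3/2}$ and $2^j=\Lambda^{o(1)}$. All statements concern sufficiently large $j$. A term $o(1)$ may depend on the order of a derivative, but is uniform in all other indices. For real vectors and integer matrices, $|\cdot|$ is the largest modulus of an entry.

A sequence of numbers is *negligible* if it is $O(\Lambda^{-r})$ for every $r$. A sequence of functions is negligible if each of its $C^r$ norms is.

A sequence of smooth functions $f_j$ of $D$ variables *has exponents* $b=(b_1,\dots,b_D)$ if
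$$\|\partial^\nu f_j\|_\infty\le\Lambda^{b\cdot\nu+o(1)}$$
for every multi-index $\nu$. If all $b_l$ are equal, we speak of a single exponent. We use three standard facts.

**(F1)** A product of $\Lambda^{o(1)}$ maps into $S^3$ with given exponents has the same exponents, by the Leibniz rule. If all derivatives of a $\mathfrak g$-valued $f$ are at most $\Lambda^{1+o(1)}$, then $\exp f$ has exponent $1$, because $\exp:\mathfrak g\to S^3$ has bounded derivatives.

**(F2)** If $\|f_j\|_\infty$ is negligible and each $C^r$ norm of $f_j$ is bounded by a power of $\Lambda$, then $f_j$ is negligible, by interpolation.

**(F3)** If $f_j$ has exponents $b$ on a torus, then deleting all Fourier modes $k$ with $|k_l|>\Lambda^{b_l+\eta}$ for some $l$ changes $f_j$ negligibly.

## 3. The frequency vector

**Lemma 3.** *For almost every $\alpha\in\mathbb R^d$ and all large $j$, there are integer matrices $W_j,N_j$ of size $d\times d$ and $V_j$ of size $10\times d$ with the following properties.*

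*(a) $W_j\alpha=\omega_j(1,\beta_j)$, where $\omega_j=\Lambda^{-2n+o(1)}$, $\beta_j\in\mathbb R^n$ and $|\beta_j|\le1$.*

*(b) $W_{j+1}=2N_jW_j$, and*
$$|W_j|\le\Lambda^{2+o(1)},\qquad |N_j|,|V_j|\le\Lambda^{1+o(1)},\qquad |V_j(1,\beta_j)|\le1.$$

*(c) Let $k=k_1+(k_2+k_3N_j+k_4V_j)W_j$, where the $k_i$ are integer row vectors with*
$$|k_1|\le\Lambda^{2+\eta},\qquad |k_2|\le\Lambda^{1+\eta},\qquad |k_3|,|k_4|\le\Lambda^{\eta}.$$
*If $k_2$ has at most $n-2$ nonzero entries and $k_4\ne0$, then $|k\cdot\alpha|\ge\omega_j\Lambda^{-n+1.7}$.*

*Proof.* By Borel–Cantelli, almost every $\alpha$ lies, for some integer $C$, in
$$\mathcal D=\{\alpha:\ |\alpha|\le C,\ \ |k\cdot\alpha|\ge C^{-1}|k|^{-n}\log^{-2}(2+|k|)\ \text{ for all }k\in\mathbb Z^d\setminus 0\}.$$
Fix $C$. The estimates below are uniform on $\mathcal D$.

*Bases.* Put $R=\Lambda^2$ and $\|k\|_\alpha=\max(|k|/R,\ R^n|k\cdot\alpha|)$. The unit ball of this norm has volume comparable to $1$, and nonzero integer vectors have norm at least $\Lambda^{-o(1)}$. By Minkowski's second theorem all successive minima are $\Lambda^{o(1)}$. Hence $\mathbb Z^d$ has a basis of vectors of norm $\Lambda^{o(1)}$ [Ca, Chs. V, VIII]. By Cramer's rule, the coordinates of any $k$ in this basis are at most $\Lambda^{o(1)}\|k\|_\alpha$.

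Tile $\mathbb R^d$ by cubes of side $R^{-d}$. The norms attached to two points of one cube are uniformly comparable. In each cube meeting $\mathcal D$ choose $\alpha_0\in\mathcal D$, and use its basis for the whole cube. For $\alpha\in\mathcal D$ in the cube, each basis vector $e$ satisfies $|e\cdot\alpha|=R^{-n}\Lambda^{o(1)}$. Here the lower bound comes from the definition of $\mathcal D$.

Let the rows of $W_j$ be $2^j$ times the basis vectors, ordered and signed so that (a) holds. The basis vectors of level $j+1$ have level-$j$ norm at most $\Lambda^{1+o(1)}$. This gives the assertions about $W_j$ and $N_j$.

*A non-resonance estimate.* Put $\tau=\Lambda^{-n+1.9}$. We claim that for almost every $\alpha\in\mathcal D$ and all large $j$,
$$|k\cdot\alpha|\ge\tau R^{-n}\quad\text{whenever }k=k_1+k_2W_j\neq0,\tag{2}$$
with $k_1,k_2$ as in (c). The set of these $k$ depends only on the cube. Vectors with $|k|\le R$ satisfy (2) throughout $\mathcal D$.

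Fix a cube and $k_2$, and let $\rho=\max(|k_2W_j|/R,\Lambda^\eta)$. The remaining vectors satisfy
$$\tfrac12\rho R\Lambda^{-\eta}\le|k|\le2\rho R.$$
If (2) fails somewhere in the cube, then $|k\cdot\alpha_0|=O(\rho R^{-n})$. The numbers $k_1\cdot\alpha_0$ are separated by at least $R^{-n}\Lambda^{-n\eta-o(1)}$. So this happens for at most $\rho\Lambda^{n\eta+o(1)}$ values of $k_1$. Each excludes a proportion at most $2\tau R/|k|\le4\tau\Lambda^\eta/\rho$ of the cube.

There are $O(\Lambda^{(n-2)(1+\eta)})$ choices of $k_2$. The total excluded proportion is therefore at most $\Lambda^{-0.1+(2n-1)\eta+o(1)}$. This is summable in $j$, and the claim follows from Borel–Cantelli.

*The matrix $V_j$.* Put $R'=\Lambda^{3-7/(4n)}$. Minkowski's first theorem and the definition of $\mathcal D$ give $k_*\in\mathbb Z^d$ with $|k_*|\le R'$ and $|k_*\cdot\alpha|=(R')^{-n+o(1)}$. Write $2^jk_*=\ell W_j$ with $\ell\in\mathbb Z^d$. Then
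$$|\ell|\le\Lambda^{1-7/(4n)+o(1)},\qquad|\ell\cdot(1,\beta_j)|=\Lambda^{-n+1.75+o(1)}.$$
Let $V_j$ have rows $\ell,b\ell,\dots,b^9\ell$, where $b=\lceil\Lambda^{2\eta}\rceil$. Then (b) holds.

If $0<|k_4|\le\Lambda^\eta$, the integer $\sum_l k_{4,l}b^l$ is nonzero and has modulus at most $b^{10}$. Hence
$$\Lambda^{-n+1.75-o(1)}\le|k_4V_j(1,\beta_j)|\le\Lambda^{-n+1.8}.$$
Also $2N_j(1,\beta_j)=(\omega_{j+1}/\omega_j)(1,\beta_{j+1})$, so
$$|k_3N_j(1,\beta_j)|\le\Lambda^{-n+\eta+o(1)}.$$
By (2), the number $|(k_1+k_2W_j)\cdot\alpha|/\omega_j$ is either zero or at least $\Lambda^{-n+1.9-o(1)}$. In both cases (c) follows. ∎

Fix such an $\alpha$ from now on.

## 4. Tools

### A smooth parametrization of Haar measure

For $\mathbf u\in\{\mathbf i,\mathbf j\}$ and $s\in\mathbb T$, write $e_{\mathbf u}(s)=\exp(2\pi s\mathbf u)$.

**Lemma 4.** *There is a smooth null-homotopic map $E:\mathbb T^5\to S^3$ that pushes Lebesgue measure to Haar measure.*

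*Proof.* On $\mathbb T^3$ consider the complex-valued functions
$$q_1=\frac{\sin2\pi x_1+\mathbf i\sin2\pi x_2}{\sqrt2},\qquad q_2=\frac{\cos2\pi x_1+\mathbf i\cos2\pi x_2}{\sqrt2}.$$
Both attain $0$ as a regular value. Put $f_0=|q_1|^2=1-|q_2|^2$ and $\Sigma=f_0^{-1}\{0,1\}$. Perturb $f_0$ near the level $1/2$ to a function $f$ that, off $\Sigma$, takes values in $(0,1)$ and has finitely many critical points, all nondegenerate. Each level $c\in(0,1)$ separates $\mathbb T^3$, so it contains regular points.

Call the Morse indices $0$ and $2$ *partners*, and likewise $1$ and $3$. We modify $f$ so that every critical point off $\Sigma$ shares its level with one of the partner index.

Let $c$ be the value of such a critical point, and let $b<a$ be sufficiently close to $c$. Near two regular points of the level $c$, insert a cancelling pair of indices $(0,1)$ and a cancelling pair of indices $(2,3)$, both with critical values $(b,a)$. This is done by rescaling and translating the standard model [Mi, Lemma 8.2]. The four new points are partnered among themselves. Take $a=c$ if the original point has odd index, and $b=c$ otherwise. Do this for each original critical point.

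In Morse coordinates, push forward Lebesgue measure times a cutoff equal to $1$ near a critical point of value $c$. Polar coordinates show that the density at $c+s$, modulo a smooth function of $s$, is as follows, where $s_\pm=\max(\pm s,0)$.

| index | $0$ | $2$ | $3$ | $1$ |
|---|---|---|---|---|
| singular part | $2\pi\sqrt{s_+}$ | $-2\pi\sqrt{s_+}$ | $2\pi\sqrt{s_-}$ | $-2\pi\sqrt{s_-}$ |

Choose a smooth positive density $\sigma$ on $\mathbb T^3$ that is constant in Morse coordinates near each of these points. Choose the constants so that, on each level, partner indices have equal total weight. The singularities cancel, so $f_*\sigma=h(s)\,ds$ with $h$ smooth on $(0,1)$. It is positive because each level has regular points.

Near $s=0$, the value $h(s)$ is $\pi$ times the mean of the smooth positive density $(q_1)_*\sigma$ over the circle of radius $\sqrt s$. This is a smooth even function of $\sqrt s$, hence a smooth function of $s$. The same argument applies at $s=1$, using $q_2$.

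Thus $\sigma/h(f)$ is a smooth positive probability density under which $f$ is uniform on $[0,1]$. By Moser's theorem [Mo], it is the image of Lebesgue measure under a diffeomorphism $\psi$ of $\mathbb T^3$. Put
$$E_0=\sqrt{f/f_0}\;q_1+\sqrt{(1-f)/(1-f_0)}\;q_2\,\mathbf j,\qquad E(x,s,s')=e_{\mathbf i}(s)\,E_0(\psi(x))\,e_{\mathbf i}(s').$$
The map $E_0$ is smooth because $f=f_0$ near $\Sigma$. It is homotopic to $q_1+q_2\mathbf j$, which factors through $\mathbb T^2$. So all three factors of $E$ are null-homotopic in $S^3$.

Finally, write $E=r_1+r_2\mathbf j$ with $r_1,r_2\in\mathbb C$. Then $|r_1|^2$, $\arg r_1$ and $\arg r_2$ are independent and uniform. This characterizes Haar measure. ∎

### Product expansions

View quaternions as complex $2\times2$ matrices with the operator norm. For $p\in\mathbb N$, $L\ge1$ and a matrix-valued $f$ on $\mathbb T^D$, put
$$\|f\|_{p,L}=\sum_{m\in\mathbb Z^D}|\hat f(m)|\,(1+|m|/L)^p.$$
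This is a translation-invariant Banach algebra norm. Integration by parts gives
$$\|f\|_{p,L}\le C_{p,D}\,L^D\max_{|\nu|\le p+D+1}L^{-|\nu|}\|\partial^\nu f\|_\infty,\tag{3}$$
where $|\nu|$ is the order of the derivative.

A *datum* is a pair $z=(z_{\mathbf i},z_{\mathbf j})\in\mathfrak g^2$ with $z_{\mathbf u}\perp\mathbf u$. Define
$$\Gamma(s;z)=\Gamma_{\mathbf j}\Gamma_{\mathbf i},\qquad \Gamma_{\mathbf u}=e_{\mathbf u}(-s)\exp(z_{\mathbf u})e_{\mathbf u}(s)=\exp\big(e_{\mathbf u}(-2s)z_{\mathbf u}\big).$$
The next lemma is an elementary form of nonlinear Fourier series. Compare the density of polynomial loops in [PS, §3.5].

**Lemma 5.** *There are absolute constants $c_0,C_0>0$ with the following property. Let $g:\mathbb T^D\to S^3$ satisfy $\varepsilon=\|g-1\|_{p,L}\le c_0$. Let $Q\ge1$, and let $m(1),\dots,m(P)$ be a list in $\mathbb Z^D$ containing every $m$ with $|m|\le LQ$. Then there are data $z_1,\dots,z_P$ of size at most $C_0\varepsilon$ such that*
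$$\sup_x\big|g(2x)-\Gamma(m(P)\cdot x;z_P)\cdots\Gamma(m(1)\cdot x;z_1)\big|\le C_0\,\varepsilon\, Q^{-p}.$$

*Proof.* Assign the datum $0$ to repeated entries and discard them. Extend the list to an enumeration of $\mathbb Z^D$. For a sequence $z$ of data put $\|z\|=\sum_{s,\mathbf u}|z_{s,\mathbf u}|(1+|m(s)|/L)^p$.

Let $\Psi(z)$ be the ordered infinite product of the functions $\exp(e_{\mathbf u}(-m(s)\cdot x)z_{s,\mathbf u})$. Expanding in the Banach algebra gives, for small $\|z\|$,
$$\log\Psi(z)=\mathcal Lz+\mathcal N(z),\qquad \mathcal Lz=\sum_{s,\mathbf u}e_{\mathbf u}(-m(s)\cdot x)z_{s,\mathbf u}.$$
Both terms are $\mathfrak g$-valued, $\mathcal N(0)=0$, and
$$\|\mathcal N(z)-\mathcal N(z')\|_{p,L}\le C(\|z\|+\|z'\|)\|z-z'\|$$
with $C$ absolute.

The map $\mathcal L$ has a right inverse $\mathcal R$ on $\mathfrak g$-valued functions, with an absolute bound. Indeed, split such a function into its components in $\mathbf i^\perp$ and in $\mathbb R\mathbf i\subset\mathbf j^\perp$. Expand each in Fourier series, viewing $\mathbf u^\perp\subset\mathfrak g$ as a line over the field $\mathbb R+\mathbb R\mathbf u$.

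The contraction principle now solves $z=\mathcal R(\log g-\mathcal N(z))$ with $\|z\|\le C_0\varepsilon$. Thus $\Psi(z)=g$. The factors with $s>P$ have $|m(s)|>LQ$, so deleting them changes the product by at most $Q^{-p}\|z\|$. Finally, replace $x$ by $2x$. ∎

### Programs and slots

A *program* is a smooth map $Z:[0,1]\times\mathbb T^n\to\mathfrak g$ vanishing near $t=0$ and $t=1$. Its *transport* $U(t,y)$ solves $\partial_tU=ZU$ with $U(0,y)=1$.

Fix $\kappa\in C_c^\infty((1/3,2/3))$ with $\kappa\ge0$ and $\int\kappa=1$. The *pulse* on $[t_0,t_0+\ell]$ with *profile* $f(y)$ is
$$\ell^{-1}\kappa\big((t-t_0)/\ell\big)f(y).$$
Its effect is to multiply the transport on the left by $\exp f(y)$.

**Lemma 6.** *For $\mathbf u\in\{\mathbf i,\mathbf j\}$ there are smooth $f_{\mathbf u},b_{\mathbf u}:\mathbb T\to\mathfrak g$ such that*
$$\exp(c\,b_{\mathbf u}(s))\exp(c\,f_{\mathbf u}(s))=e_{\mathbf u}(cs)\qquad\text{for all }c\in\mathbb Z.$$

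*Proof.* Let $\sigma$ be a smooth function on $[0,1]$ equal to $0$ near $0$, to $1/2$ on $[1/3,2/3]$, and to $1$ near $1$. Put $b_{\mathbf u}=2\pi\sigma\mathbf u$ on $[0,1/3]$ and $b_{\mathbf u}=2\pi(\sigma-1)\mathbf u$ on $[2/3,1]$. On the middle third, join $\pi\mathbf u$ smoothly to $-\pi\mathbf u$ within the sphere of radius $\pi$.

On that sphere $\exp(cb_{\mathbf u})=(-1)^c$. Hence $\exp(cb_{\mathbf u})=e_{\mathbf u}(c\sigma)$ everywhere. Take $f_{\mathbf u}(s)=2\pi(s-\sigma(s))\mathbf u$. ∎

A *slot* with *charge* $c\in\mathbb R^n$ and datum $z$ is an interval divided into $2(4n+1)$ equal parts, each carrying a pulse. First for $\mathbf u=\mathbf i$ and then for $\mathbf u=\mathbf j$, the profiles are, in order:

- the $2n$ *winding* profiles $c_1f_{\mathbf u}(y_1),\ c_1b_{\mathbf u}(y_1),\dots,c_nf_{\mathbf u}(y_n),\ c_nb_{\mathbf u}(y_n)$;
- the *data* profile $z_{\mathbf u}$;
- the $2n$ *unwinding* profiles, which are the negatives of the winding profiles in reverse order.

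If $c\in\mathbb Z^n$, the total effect of the slot is $\Gamma(c\cdot y;z)$. If $z=0$, its total effect is $1$ for every real $c$.

Split each $n$-vector as $y=(y',y'')$, with $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ coordinates. A slot is *subordinate* to $\bar c\in\mathbb Z^n$ if one of the following holds:

- $c=\bar c$;
- $z=0$ and $c''=0$;
- $z=0$ and $c'=\bar c'$.

**Lemma 7.** *Suppose a slot has length at least $\Lambda^{-o(1)}$, has bounded datum, and is subordinate to $\bar c$, with $|c|,|\bar c|\le\Lambda^{1+o(1)}$. On any $t$-interval meeting the support of at most one of its pulses, the transport of the slot has the form*
$$A(t,y^*)\,B(\bar c\cdot y),$$
*where $y^*$ is $y'$ or $y''$. Both factors are $S^3$-valued, $A$ has exponent $1$, and $B$ has exponent $0$.*

*Proof.* Consider the half of the slot belonging to $\mathbf u$. Let $R_*$ be the effect of all its winding pulses. The transport from the start of this half has one of the forms
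$$R,\qquad \exp(\lambda(t)z_{\mathbf u})R_*,\qquad R\cdot R_*^{-1}\exp(z_{\mathbf u})R_*.$$
Here $0\le\lambda\le1$, and $R$ is an initial product of winding exponentials, the last possibly incomplete.

The factor $R_*^{-1}\exp(z_{\mathbf u})R_*$ is either $1$ or $\Gamma_{\mathbf u}$ evaluated at $\bar c\cdot y$. The same is true of the effect of a preceding half. These factors go into $B$.

It remains to treat $R$, of which $R_*$ is a special case. If $R$ involves only the first group of coordinates, or if $c''=0$, it is a function of $(t,y')$. Otherwise $c'=\bar c'$, and
$$R=A_0(t,y'')\,e_{\mathbf u}(\bar c'\cdot y')=\big[A_0(t,y'')\,e_{\mathbf u}(-\bar c''\cdot y'')\big]\,e_{\mathbf u}(\bar c\cdot y).$$
The bounds follow from (F1). ∎

### Enumerating a box with short periods

**Lemma 8.** *For every large integer $K$ there is a set $\mathcal P$ of primes, all at most $(\log K)^2$, whose product $P(K)$ lies in $[K,K^{2d}]$, with the following property. There are $q$-periodic maps $m_q:\mathbb Z\to\mathbb Z^d$, for $q\in\mathcal P$, with $|m_q|\le K^2$, such that*
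$$m(s)=\sum_{q\in\mathcal P}m_q(s)$$
*takes every value in $\{m\in\mathbb Z^d:|m|\le K\}$ on any $P(K)$ consecutive integers.*

*Proof.* Split the first primes into $d$ consecutive groups, ending each group as soon as its product exceeds $2K$. This uses $O(\log K)$ primes. By Chebyshev's bound they are at most $(\log K)^2$, so each group has product at most $K^2/2$.

If the $l$-th group is $q_1,q_2,\dots$, let the $l$-th coordinate of $m(s)$ be
$$-K+(s\bmod q_1)+q_1(s\bmod q_2)+q_1q_2(s\bmod q_3)+\cdots.$$
Apply the Chinese remainder theorem. ∎

## 5. Each program simulates the next

At level $j$ we work on the torus with coordinate $w=(t,w_\perp)\in\mathbb T\times\mathbb T^n$, carrying the flow of velocity $(1,\beta_j)$. Eventually $w=W_j\theta$. For $0\le t\le1$, the variable $y=w_\perp-t\beta_j$ is constant along this flow. Through this substitution, every program is a smooth function of $w\in\mathbb T^d$.

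Introduce the slow variables
$$x=N_jw\in\mathbb T^d,\qquad v=(v^+,v^-)=V_jw\in\mathbb T^5\times\mathbb T^5.$$
The coordinate of level $j+1$ is $2x$. Put $\delta=\omega_{j+1}/\omega_j=\Lambda^{-n+o(1)}$. The velocities of $x$ and $v$ are
$$\dot x=\tfrac\delta2(1,\beta_{j+1}),\qquad\dot v=V_j(1,\beta_j).$$
Their values at $t=0$ are
$$x_0=x-t\dot x=N_j(0,y),\qquad v_0=v-t\dot v=V_j(0,y).$$

For a $\mathfrak g$-valued function $Y$ on the torus of level $j+1$, define $T_Y(t,\xi)$ by
$$\partial_tT_Y(t,\xi)=\delta\,Y(\xi+2t\dot x)\,T_Y(t,\xi),\qquad T_Y(0,\xi)=1.$$
The Dyson series gives
$$\|T_Y(1,\cdot)-1\|_{p,L}\le\exp(\delta\|Y\|_{p,L})-1.\tag{4}$$
The same estimate holds for transport along any linear flow on any torus.

Let $I^+=[1/8,3/8]$ and $I^-=[5/8,7/8]$.

**Proposition 9.** *For each sign and all large $j$ there is a program $Z_j^\pm$, with transport $U_j^\pm$, such that the following hold.*

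*(i) $Z_j^\pm$ consists of non-overlapping slots in $I^\pm$. They have lengths at least $\Lambda^{-o(1)}$, bounded data, and charges at most $\Lambda^{1+o(1)}$.*

*(ii) Each slot is subordinate to a vector $\bar c$ with $\bar c\cdot y=m\cdot(x_0,v_0^\pm)$, where $m\in\mathbb Z^{d+5}$ and $|m|\le\Lambda^{o(1)}$.*

*(iii) The difference $U_j^\pm(1,y)-\Omega_j^\pm(y)$ is negligible, where*
$$\Omega_j^\pm(y)=E(2v_0^\pm+2\dot v^\pm)\;T_{Z_{j+1}^\pm}(1,2x_0)\;E(2v_0^\pm)^{-1}.$$

*Proof.* Fix the sign and omit it.

Applying Lemma 5 directly to all of $Z_{j+1}$ would require more slots at level $j$ than at level $j+1$, which is impossible for all $j$. We avoid this by prescribing most charges in advance, in a form that can be simulated with few slots.

**Step 1: parameters.** Fix $\chi_1,\chi_2\in C_c^\infty((0,1))$, with $\chi_2=1$ on $[1/3,2/3]$ and $\chi_1=1$ on $\operatorname{supp}\chi_2$. Fix also a smooth homotopy from $1$ to $E$.

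Below, $C_p$ is a constant depending only on $p$, $d$ and the fixed functions chosen so far. Choose integers $p_j\to\infty$ so slowly that $C_{p_j}\le j$, and put
$$Q_j=\big\lceil\Lambda^{1/\sqrt{p_j}}+(\log\Lambda)^4\big\rceil.$$
Then $Q_j=\Lambda^{o(1)}$, and $Q_j^{-p_j}$ is negligible. Using Lemma 8, define recursively in $i\ge1$
$$S_{j,0}=8jQ_j^{3d},\qquad K_{j,i}=Q_jS_{j+1,i-1},\qquad S_{j,i}=24j\,P(K_{j,i}).$$
For each fixed $i$ we have $S_{j,i}=\Lambda^{o(1)}$. Choose a nondecreasing sequence of integers $h_j\to\infty$, with $1\le h_j\le j$, growing so slowly that
$$\max_{i\le h_j}S_{j,i}=\Lambda^{o(1)}.$$
Then $K_{j,i}$ and $S_{j+1,i-1}$ are also $\Lambda^{o(1)}$, uniformly for $1\le i\le h_j$.

**Step 2: layout.** Divide $I^\pm$ into $2j$ segments of length $1/(8j)$. Divide the first and last segments into $Q_j^{3d}$ slots each. The part of $Z_j$ on these two segments is called $Y_{j,0}$, and is chosen in Step 5.

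For $1\le i\le h_j$, divide segment number $i+1$ into $3P$ slots, where $P=P(K_{j,i})$. They have length $1/S_{j,i}$. Number them $s=0,\dots,3P-1$. Take $m(s)$ from Lemma 8, and define $\bar c(s)$ by $\bar c(s)\cdot y=m(s)\cdot x_0$. Give slot $s$ the charge
$$c(s)=\Big(\chi_1\big(\tfrac{s}{3P}\big)\,\bar c(s)',\ \ \chi_2\big(\tfrac{s}{3P}\big)\,\bar c(s)''\Big).$$
Its datum will vanish unless $P\le s<2P$, and in that range $c(s)=\bar c(s)$. Thus slot $s$ is subordinate to $\bar c(s)$.

The winding and unwinding pulses of this segment form its *carrier*. Its data pulses form a program $Y_{j,i}$, chosen in Step 6. On all other segments $Z_j=0$. The carriers of all levels are now completely defined.

**Step 3: decomposing the carriers.** Consider a carrier of level $j+1$, on a segment starting at $t_0$. Write $S=S_{j+1,i}$ and $P=P(K_{j+1,i})$. In this step $t,y,w$ are the coordinates of level $j+1$.

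Profiles are linear in the charge. We may therefore split the carrier according to the position of a pulse within its slot, and according to the prime $q$ in $m=\sum m_q$. This gives *elementary summands*
$$Y=\sum_{s=0}^{3P-1}\gamma(s)\,\chi\big(\tfrac{s}{3P}\big)\,S\,\kappa_*\big(S(t-t_0)-s\big)\,f(y_l).$$
Here $\gamma$ is $q$-periodic, with $|\gamma|\le\Lambda^{3/2+o(1)}$ and $q\le(\log\Lambda)^2$. The functions $\chi,\kappa_*,f$ come from a fixed finite list, and $\chi,\kappa_*$ are supported in $(0,1)$. All the carriers of level $j+1$ together have at most $8n(j+1)(\log\Lambda)^2$ elementary summands.

The integers $S$ and $St_0$ are divisible by $q$. Hence $Y$ is the restriction to $\zeta=(S/q)t \bmod 1$ of the following smooth function on $\mathbb T^d\times\mathbb T$, written for $0\le t,\zeta<1$:
$$Y^\sharp(w,\zeta)=\sum_{r=0}^{q-1}\gamma(r)\,S\,\kappa_*(q\zeta-r)\;\chi\Big(8(j+1)(t-t_0)-\frac{q\zeta-r}{3P}\Big)f(y_l).$$
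Each derivative of $Y^\sharp$ costs only a factor $O(q+j)\le Q_j$. By (3),
$$\delta\|Y^\sharp\|_{p_j,Q_j}\le C_{p_j}\Lambda^{-n+3/2+o(1)}.$$
Transport $Y^\sharp$ along the linear flow on $\mathbb T^{d+1}$ that extends the given flow on this subtorus. By (4), we obtain $g_Y:\mathbb T^{d+1}\to S^3$ with
$$T_Y(1,w)=g_Y\big(w,(S/q)t\big),\qquad\|g_Y-1\|_{p_j,Q_j}=o(1).\tag{5}$$

**Step 4: factorization.** Whatever the remaining choices are, distinct pulses of $Z_{j+1}$ have $t$-supports at distance at least $\Lambda^{-o(1)}>\delta$. So an orbit segment of duration $\delta$ at level $j+1$ meets at most one pulse. Along that segment, the elementary summands contributing to the pulse are multiples of a single vector of $\mathfrak g$.

It follows that $T_{Z_{j+1}}(1,\cdot)$ is the product, *in any order*, of the maps $T_Y(1,\cdot)$. Here $Y$ runs over the elementary summands and over the programs $Y_{j+1,i}$ with $0\le i\le h_{j+1}$.

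**Step 5: choice of $Y_{j,0}$.** Subdividing the fixed homotopy writes each of $E^{-1}$ and $E(\cdot+2\dot v)$ as a product of $j^2$ maps $g$ with
$$\|g-1\|_{p_j,Q_j}\le C_{p_j}/j^2\le1/j.$$
Apply Lemma 5, with $p=p_j$ and $L=Q=Q_j$, to these maps and to all the maps $g_Y$ in (5). Evaluate the resulting products at $v_0$, or at $(x_0,(S/q)x_{0,1})$ respectively, where $x_{0,1}$ is the first coordinate of $x_0$. Each factor $\Gamma$ is then the effect of a slot whose integer charge is as in (ii).

In the first segment, place the slots for $E(2v_0)^{-1}$, followed by those for all the elementary summands. In the last segment, place those for $E(2v_0+2\dot v)$. Each segment needs at most
$$Q_j(2Q_j^2+1)^{d+1}\le Q_j^{3d}$$
slots. Give the unused slots zero charge and datum.

This defines $Y_{j,0}$ for every large $j$, using only the carriers of level $j+1$.

**Step 6: choice of $Y_{j,i}$.** We use induction on $i\ge1$, simultaneously for all large $j$ with $h_j\ge i$. Let $\mu_{j,0}\le\Lambda^{1+o(1)}$ bound the charges and data of $Y_{j,0}$. For $i\ge1$, let $\mu_{j,i}$ be the largest size of a datum of $Y_{j,i}$.

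Put $L=S_{j+1,i-1}$. The explicit form of the pulses and (3) give
$$\delta\|Y_{j+1,i-1}\|_{p_j,L}\le\delta\, C_{p_j}L^{d+1}\mu_{j+1,i-1}\le\Lambda^{-5}\mu_{j+1,i-1}.$$
The last inequality holds for $j$ beyond a threshold independent of $i\le h_j$.

Apply Lemma 5 to $T_{Y_{j+1,i-1}}(1,\cdot)$, with this $L$, with $p=p_j$ and $Q=Q_j$, and with the list $m(P),\dots,m(2P-1)$ of Step 2. We obtain data for which segment $i+1$ has total effect
$$T_{Y_{j+1,i-1}}(1,2x_0)+O(Q_j^{-p_j}),$$
and $\mu_{j,i}\le\Lambda^{-4}\mu_{j+1,i-1}$. Since $\mu_{j+1,0}\le\Lambda^{3/2+o(1)}$, induction gives
$$\mu_{j,i}\le\Lambda_{j+i}^{-1}\qquad(i\ge1).\tag{6}$$
These bounds also ensure the smallness hypothesis of Lemma 5 at every step.

**Step 7: conclusion.** Properties (i) and (ii) hold by construction.

Every factor in Step 4 has been reproduced, except those coming from $Y_{j+1,i}$ with $i\ge h_j$. By (6), these differ from $1$ by $O(\Lambda_{j+1+h_j}^{-1})$. This is negligible because $h_j\to\infty$. All other errors sum to at most $\Lambda^{o(1)}Q_j^{-p_j}$.

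This proves (iii) in the uniform norm. Both sides have exponent $1$, so (F2) gives (iii) in every $C^r$ norm. ∎

By (i), for every $r$,
$$\|Z_{j+1}^\pm\|_{C^r}\le\Lambda^{3/2+o(1)}.\tag{7}$$

## 6. The vector field

We again omit the sign, so that $v$ stands for $v^\pm$, and we write $T=T_{Z_{j+1}}$. For independent variables $\tau\in[-1,1]$, $x\in\mathbb T^d$ and $v\in\mathbb T^5$, put
$$J(\tau,x,v)=E(2v-2\tau\dot v)\;T(\tau,2x-2\tau\dot x)^{-1}.$$
By (7) and the size of $\delta$, the map $J$ has exponent $0$. By Lemma 4,
$$v\mapsto J(\tau,x,v)\ \text{ pushes Lebesgue measure to Haar measure, for all }\tau,x.\tag{8}$$

Now substitute the slow variables, as functions of $w$. The identity $T(t,\xi)=T(t-1,\xi+2\dot x)\,T(1,\xi)$ gives
$$\Omega_j(y)\,J(t,x,v)=J(t-1,x,v)\qquad(0\le t\le1).\tag{9}$$
By Proposition 9(iii), we have $\Omega_j=\exp(r_j)\,U_j(1,\cdot)$ with $r_j:\mathbb T^n\to\mathfrak g$ negligible. Fix a smooth $\chi_0$ equal to $0$ on $[0,7/8]$ and to $1$ near $1$. Define
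$$G_j(w)=\exp\big(\chi_0(t)r_j(y)\big)\,U_j(t,y)\,J(t,x,v)\qquad(0\le t\le1).\tag{10}$$

Near $t=0$ this equals $J(t,x,v)$. Near $t=1$ it equals $J(t-1,x,v)$, by (9). So $G_j$ is a smooth map $\mathbb T^d\to S^3$. It has exponent $1$, by (F1) and Lemma 3(b).

Differentiating along the flow, that is, in $t$ at fixed $y$, we get
$$\partial_tG_j=(Z_j+R_j)\,G_j-G_j\,\delta Z_{j+1}(2x),\qquad R_j=\chi_0'(t)\,r_j(y).\tag{11}$$
The function $R_j$ is negligible.

Fix a large $j_0$. On the original torus put
$$H_{j_0}=1,\qquad H_{j+1}(\theta)=H_j(\theta)\,G_j(W_j\theta).$$
The derivatives of order $r$ of $G_i(W_i\theta)$ are at most $\Lambda_i^{3r+o(1)}=\Lambda_{i+1}^{2r+o(1)}$. Hence $H_j$ has exponent $2$, by (F1). With $\partial_\alpha=\alpha\cdot\nabla$, define
$$a_j=(\partial_\alpha H_j)H_j^{-1}+\omega_j\,H_j\,Z_j(W_j\theta)\,H_j^{-1}.\tag{12}$$
By (11),
$$a_{j+1}-a_j=\omega_j\,H_j\,R_j(W_j\theta)\,H_j^{-1},$$
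which is negligible.

Restoring the signs, $a_j^\pm$ converges in $C^\infty(\mathbb T^d,\mathfrak g)$ to a limit $a^\pm$, and $a^\pm-a_j^\pm$ is negligible. We define $X$ by (1) with these $a^\pm$.

## 7. Solving the cohomological equation

Until the proof of Theorem 1, let $\varphi\in C^\infty(M)$ satisfy $\int_{S^3}\varphi(\theta,g)\,dg=0$ for every $\theta$. Put
$$F_j(\theta,g)=\varphi\big(\theta,\ H_{j+1}^+(\theta)\,g\,H_{j+1}^-(\theta)^{-1}\big).$$

**Proposition 10.** *Up to an error with negligible uniform norm, $F_j$ is a sum of at most $\Lambda^{C}$ terms $e^{2\pi ik\cdot\theta}\phi(g)$, each satisfying*
$$|k\cdot\alpha|\ge\omega_j\Lambda^{-n+1.7},\qquad\|\phi\|_{C^r(S^3)}\le C_r\ \text{ for all }r.$$
*Here $C$ depends only on $d$, and $C_r$ only on $r$ and $\varphi$.*

*Proof.* Take a partition of unity on the $t$-circle by $\Lambda^{o(1)}$ functions $\psi$ of exponent $0$, with $0\le\psi\le1$. Choose each to be supported in an arc that is shorter than $1/8$ and meets the support of at most one pulse of $Z_j^+$ or $Z_j^-$. It suffices to treat each $\psi(t)F_j$, where $t$ is the first coordinate of $W_j\theta$.

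The arc misses at least one of $I^+$ and $I^-$. Suppose it misses $I^-$; the other case is symmetric. By (9) and (10), on this arc and up to a negligible error,
$$G_j^-=J^-(\tau,x,v^-),$$
where $\tau$ is the lift of $t$ to $(-1/8,5/8)$.

If the arc also misses $I^+$, the analogous formula holds for $G_j^+$. Otherwise the arc lies in $(0,1/2)$. Apply Lemma 7 to the current slot. The completed slots have effects $1$ or $\Gamma(\bar c\cdot y;z)$. Using Proposition 9(ii) and (F1), we obtain
$$G_j^+=A(t,y^*)\;B(x-t\dot x,\ v^+-t\dot v^+)\;J^+(t,x,v^+),$$
where $A$ has exponent $1$ and $B$ has exponent $0$. The variables $(t,y^*)$ involve at most
$$1+\lceil n/2\rceil\le n-2$$
coordinates of $w$. This inequality is the reason for the assumption $n\ge6$.

In either case, up to a negligible error, $G_j^+=\widehat G(w,x,v^+)$ on the arc. The map $\widehat G$ has exponent $1$ in $w$ and exponent $0$ in $(x,v^+)$. It depends on at most $n-2$ coordinates of $w$, including $t$.

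Now regard $\theta,w,x,v$ as *independent* torus variables, and set
$$\widehat F=\psi(t)\,\varphi\Big(\theta,\ H_j^+(\theta)\,\widehat G(w,x,v^+)\;g\;J^-(\tau,x,v^-)^{-1}H_j^-(\theta)^{-1}\Big).$$
Uniformly in $g$, this function has exponent $2$ in $\theta$, exponent $1$ in $w$, and exponent $0$ in $(x,v)$. The variable $v^-$ occurs only in $J^-$. By (8) and the hypothesis on $\varphi$,
$$\int_{\mathbb T^5}\widehat F\,dv^-=0.$$

Expand $\widehat F$ in Fourier series in $(\theta,w,x,v)$, with dual variables $(k_1,k_2,k_3,k_4)$, and truncate it by (F3). Polynomially many modes remain. Each has $k_4\ne0$ and satisfies all the hypotheses of Lemma 3(c). Each coefficient is an average of isometric translates of the functions $\varphi(\theta,\cdot)$, with weights of modulus at most $1$. So its $C^r(S^3)$ norm is bounded.

Finally substitute $w=W_j\theta$, $x=N_jw$ and $v=V_jw$. The mode $(k_1,k_2,k_3,k_4)$ becomes $e^{2\pi ik\cdot\theta}$ with $k$ as in Lemma 3(c), which gives the lower bound. ∎

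The flow of $X$ is
$$\Phi_s(\theta,g)=\big(\theta+s\alpha,\ C_s^+(\theta)\,g\,C_s^-(\theta)^{-1}\big),$$
where $\partial_sC_s^\pm=a^\pm(\theta+s\alpha)C_s^\pm$ and $C_0^\pm=1$. It preserves Haar measure. Each $C_s^\pm$ is a product of at most $|s|+1$ maps from a bounded subset of $C^\infty(\mathbb T^d,S^3)$. Hence
$$\|f\circ\Phi_s\|_{C^r}\le C_r(1+|s|)^r\|f\|_{C^r}.\tag{13}$$
Define times and averaging operators by
$$\Theta_j=\omega_j^{-1}\Lambda^{n-1.6}=\Lambda^{3n-1.6+o(1)},\qquad \mathcal A_jf=\int_0^1\kappa(s)\,f\circ\Phi_{s\Theta_j}\,ds.$$

**Proposition 11.** *The sequence $\mathcal A_j\varphi$ is negligible.*

*Proof.* By (13) and (F2), it suffices to bound the uniform norm.

Replacing $a^\pm$ by $a_{j+1}^\pm$ changes $C_s^\pm$ by at most $|s|\,\|a^\pm-a_{j+1}^\pm\|_\infty$. This is negligible for $|s|\le\Theta_j$. By (12), the maps $H_{j+1}^\pm$ conjugate the modified flow to the flow generated by $\omega_{j+1}Z_{j+1}^\pm(W_{j+1}\theta)$.

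So, up to a negligible error, each value of $\mathcal A_j\varphi$ has the form
$$\int_0^1\kappa(s)\,F_j\big(\theta+s\Theta_j\alpha,\ g(s)\big)\,ds,$$
where $g'=b^+g-gb^-$ and
$$b^\pm(s)=\Theta_j\omega_{j+1}\,Z_{j+1}^\pm\big(W_{j+1}\theta+s\,\Theta_j\omega_{j+1}(1,\beta_{j+1})\big).$$
Now $\Theta_j\omega_{j+1}=\Lambda^{-1.6+o(1)}$. By (7), the functions $b^\pm$ and all their derivatives are bounded uniformly in $j$ and $\theta$. The same then holds for all derivatives of $g(s)$.

Insert the expansion of Proposition 10. Each term is an integral of $e^{2\pi is\Theta_jk\cdot\alpha}$ against a compactly supported function with uniformly bounded derivatives, and
$$\Theta_j|k\cdot\alpha|\ge\Lambda^{0.1}.$$
Integrating by parts $r$ times bounds the sum by $O_r(\Lambda^{C-r/10})$. Since $r$ is arbitrary, the result follows. ∎

**Proof of Theorem 1.** Define
$$\mathcal B_jf=-\int_0^1\kappa(s)\int_0^{s\Theta_j}f\circ\Phi_\tau\,d\tau\,ds.$$
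Then $X\mathcal B_j=1-\mathcal A_j$. By (13), the norm of $\mathcal B_j$ on each $C^r(M)$ is bounded by a power of $\Lambda_j$. By Proposition 11, the series
$$u=\mathcal B_{j_0}\varphi+\sum_{j\ge j_0}\big(\mathcal B_{j+1}\mathcal A_j\varphi-\mathcal B_j\mathcal A_{j+1}\varphi\big)$$
converges in $C^\infty(M)$. The operators $\mathcal A_j$ commute, so
$$Xu=(1-\mathcal A_{j_0})\varphi+\sum_{j\ge j_0}(\mathcal A_j-\mathcal A_{j+1})\varphi=\varphi.$$

A general smooth function of mean zero is the sum of such a $\varphi$ and a mean-zero function of $\theta$. On functions of $\theta$ we have $X=\partial_\alpha$. Since $\alpha$ is Diophantine, Fourier series solve the equation there. This proves part 1.

For part 2, let $u$ be a distribution with $Xu$ smooth. Since $X$ preserves Haar measure, $Xu$ has mean zero. By part 1, $Xu=Xu_0$ for some smooth $u_0$. The distribution $u-u_0$ then annihilates $XC^\infty(M)$, which consists of all smooth functions of mean zero. So $u-u_0$ is constant, and $u$ is smooth. ∎

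**Proof of Corollary 2.** Take $d=n+1$. Let $f$ be the return map of $\Phi$ to the section $\{\theta_1=0\}\cong\mathbb T^n\times S^3$. It preserves Haar measure, and the return time is the constant $\ell=1/|\alpha_1|$.

Given a smooth function $\varphi$ of mean zero on the section, define
$$\tilde\varphi(\Phi_s(\xi))=\ell^{-1}\kappa(s/\ell)\,\varphi(\xi)\qquad(0\le s\le\ell).$$
This is a smooth function of mean zero on $M$. Solve $Xu=\tilde\varphi$ and integrate over one return. This gives $u\circ f-u=\varphi$ on the section. ∎
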